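\documentclass{amsart}

\usepackage{amsmath,amssymb,parskip}
\usepackage{hyperref}

\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemm}[theo]{Lemma}
\newtheorem{rem}[theo]{Remark}
\newenvironment{rema}{\begin{rem}\rm }{\hfill $\blacktriangleleft$\end{rem}}

\def\Z{\mathbb Z}
\def\R{\mathbb R}
\def\C{\mathbb C}
\def\T{\mathbb T}
\def\X{\mathbb X}
\def\F{\mathbb F}
\def\CP{\mathbb C\mathbb P}
\def\Sei{\mathcal S}
\def\Ham{\mathrm{Ham}}
\def\id{\mathrm{id}}
\def\Piuniv{\Pi^{\mathrm{univ}}}

\begin{document}

\title[Hamiltonian loops on symplectically aspherical manifolds]{Non-contractible Hamiltonian loops on closed symplectically aspherical manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}


\subjclass[2020]{Primary 53D45; Secondary 53D12, 57S05, 57R60}
\keywords{Seidel morphism, symplectically aspherical manifolds, exotic spheres, toric symplectic manifolds}

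\begin{abstract}
In every even dimension at least $12$, we construct closed K\"ahler manifolds with $\pi_2=0$ whose Hamiltonian diffeomorphism group is not simply connected. Their Seidel morphism is trivial, and its kernel can need arbitrarily many generators. We also compute the kernel of Seidel's morphism for every symplectic form on the 2--point blow-up of $S^2\times S^2$.
\end{abstract}

\maketitle

\section{Introduction}

This paper is about how much of the fundamental group of the Hamiltonian diffeomorphism group can escape Seidel's morphism
\[
\Sei\colon \pi_1(\Ham(M,\omega))\longrightarrow QH_*(M,\omega)^\times
\]
of a closed symplectic manifold \cite{Seidel,LMP}. Quantum homology is taken with coefficients in $\Piuniv[q,q^{-1}]$, where $\deg q=2$ and $\Piuniv$ is the field of series $\sum r_\kappa t^\kappa$ with rational coefficients and real exponents decreasing to $-\infty$.

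Anjos and Leclercq \cite{AL} found the first non-trivial elements of $\ker\Sei$. They live on the blow-ups of the monotone $S^2\times S^2$ at two balls of the same size. We go beyond this result in the two classes of manifolds considered in \cite{AL}.

\subsection*{Symplectically aspherical manifolds}

If $\omega$ and $c_1$ vanish on $\pi_2(M)$, then $\Sei$ is trivial; see \cite{Schwarz} and \cite[Section 1]{AL}. Any non-contractible Hamiltonian loop on such a manifold is therefore undetected. Anjos and Leclercq point out that they know of no such loop, and to our knowledge none has been found since. Our main result is that they exist.

\begin{theo}\label{theo:aspherical}
Let $n\geq 6$ and $r\geq1$. There is a smooth complex projective variety $X$ of complex dimension $n$, with $\pi_2(X)=0$, and a K\"ahler form $\omega$ on $X$ such that $\pi_1(\Ham(X,\omega))$ has a subgroup which maps onto $(\Z/p)^r$. Here $p=2$ for $n=6,7$, and $p=3$ for $n\geq 8$.

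In particular, $\ker\Sei$ is the whole group $\pi_1(\Ham(X,\omega))$, and it cannot be generated by fewer than $r$ elements.
\end{theo}

The simplest example is a smooth hypersurface of multidegree $(5,\dots,5)$ in a product of seven square elliptic curves, with the restriction of the flat form.

The loops we use are due to Dimitroglou Rizell and Evans \cite{DRE}, and come from varying the parametrization of a Dehn twist. They proved that these loops can be non-contractible in the compactly supported symplectomorphism groups of $T^*S^n$ and of the $A_m$ Milnor fibres, by suspending a contraction to an exotic Lagrangian sphere. Porcelli and Smith \cite{PS} extended the corresponding statement about $\pi_0$ to many affine varieties. All of these manifolds are open and exact, whereas a contraction in a closed manifold need not stay in any exact domain.

The new step is to take a \emph{real} hypersurface of an abelian variety. A covering of it is a closed complex hypersurface of the cotangent bundle of a torus, and it cuts the zero section along its real locus. Every contraction lifts to this covering. Its suspension can then be shrunk and inserted into the zero section.

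\subsection*{Symplectic toric manifolds}

The 2--point blow-up of $S^2\times S^2$ is also the 3--point blow-up $\X_3$ of $\CP^2$. Denote by $H$ the class of a line and by $E_1,E_2,E_3$ the exceptional classes. Up to diffeomorphism, a symplectic form on $\X_3$ is a blow-up form, determined by the positive numbers $\nu=\omega(H)$ and $\delta_i=\omega(E_i)$, and we may assume $\delta_1+\delta_2+\delta_3\leq\nu$; see \cite[Section 2.1]{AP}. Such a form is toric, with moment polygon a triangle whose three corners have been cut off. Let $\Gamma_i$ be the circle action given by the outward primitive normal to the facet of $E_i$.

\begin{theo}\label{theo:kernel}
If $\delta_1+\delta_2+\delta_3<\nu$, Seidel's morphism of $(\X_3,\omega)$ is injective. If $\delta_1+\delta_2+\delta_3=\nu$, its kernel is generated by the classes $2(\Gamma_i-\Gamma_j)$ with $\delta_i=\delta_j$. It is then free abelian of rank $3-\#\{\delta_1,\delta_2,\delta_3\}$.
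\end{theo}

The manifolds of \cite{AL} have $(\delta_1,\delta_2,\delta_3)=(1-c,1-c,c)$ and $\nu=2-c$, and the loop found there is $2(\Gamma_1-\Gamma_2)$. Up to scale, this family with $0<c<1$ is thus the entire locus of non-injectivity. That loop generates the kernel except in the monotone case, where the kernel has rank 2.

\subsection*{Discussion of the remaining cases}

One would like Theorem \ref{theo:aspherical} to hold in every even dimension at least 4. We do not reach dimensions 4 to 10. Dimension 10 would follow from Proposition \ref{prop:suspension} if some exotic 7--sphere were shown to have no Lagrangian embedding in $T^*S^7$. Our obstruction takes values in finite groups, so it does not produce loops of infinite order. Finally, our examples have $\pi_2=0$ but are not $K(\pi,1)$'s.

\section{Background and guide to Sections \ref{sec:blowup} and \ref{sec:hypersurfaces}}\label{sec:background}

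We collect here the results on which the proofs rely. Parts \textbf{A} and \textbf{B} are used for Theorem \ref{theo:kernel}, and Parts \textbf{C} and \textbf{D} for Theorem \ref{theo:aspherical}.

\textbf{A. Seidel elements.} Consider a facet of a toric symplectic 4--manifold, with homology class $A$. Let $\Gamma$ be the circle action given by its outward primitive normal, and $\kappa$ the maximum of the normalized moment map of $\Gamma$. If all facets have $c_1>0$, then $\Sei(\Gamma)=A\otimes q\,t^\kappa$ by \cite[Theorem 1.10]{MT}. If all facets have $c_1\geq0$, while $c_1(A)=0$ and the two adjacent facets have $c_1>0$, then by \cite[Theorem 4.5, case (2a)]{AL14}
\begin{equation}\label{eq:nef}
\Sei(\Gamma)=A\otimes q\,\frac{t^{\kappa}}{1-t^{-\omega(A)}}\,.
\end{equation}

\textbf{B. The fundamental group of $\Ham(\X_3,\omega)$.} Let $N_\omega$ be the number of classes of symplectic $(-2)$--spheres. The subgroup $\mathcal T$ generated by the $\Gamma_i$'s is the fundamental group of the torus, and there is an exact sequence
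\begin{equation}\label{eq:pi1}
0\longrightarrow \mathcal T=\Z^3/\Z(1,1,1)\longrightarrow\pi_1(\Ham(\X_3,\omega))\longrightarrow\Z^{N_\omega}\longrightarrow0\,.
\end{equation}
This is the sequence of \cite[Section 1.2]{LL}; see also \cite{AP}. There, the first term appears as $\pi_1(\mathrm{Stab}(D))\cong\Z^2$ for a configuration $D$ of exceptional spheres, which we may take in the toric boundary. Differentiating at a node of $D$ gives a left inverse to $\pi_1(T^2)\to\pi_1(\mathrm{Stab}(D))$, so this map is an isomorphism.

\textbf{C. Homotopy spheres.} Let $\Theta_d$ be the group of homotopy $d$--spheres and $bP_{d+1}$ the subgroup of those which bound parallelizable manifolds. For $d\geq5$, the normal invariant is a morphism $\Theta_d\to\pi_d(G/O)$ with kernel $bP_{d+1}$. The quotient $\Theta_d/bP_{d+1}$ has order $2$, $4$, $6$ for $d=8,9,10$ respectively \cite{KM}.

Let $\phi=(\phi_s)_{s\in\R}$ be a smooth loop of compactly supported diffeomorphisms of an open $n$--ball $B$, with $\phi_s=\id$ for $s\notin(0,1)$. Cut $S^{n+2}$ along an embedded copy of $B\times\R$ and reglue by $(x,s)\mapsto(\phi_s(x),s)$. The result is a homotopy sphere $\Sigma_\phi$. The map $\phi\mapsto\Sigma_\phi$ is a morphism $\pi_1(\mathrm{Diff}_c(B))\to\Theta_{n+2}$, and it is onto for $n\geq5$ by Cerf's pseudo-isotopy theorem \cite{Cerf}.

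\textbf{D. Lagrangians in cotangent bundles.} The first obstruction we need rests on work of Abouzaid \cite{Abouzaid} and Ekholm--Smith \cite{ES}.

\begin{theo}[{\cite[Section 1]{DRE}}]\label{theo:DRE}
If $\Sigma\in\Theta_d$ has a Lagrangian embedding in $T^*S^d$ which meets some fibre transversally in exactly one point, then $\Sigma\in bP_{d+1}$.
\end{theo}

The second one is only used in real dimension at least 18.

\begin{theo}[Abouzaid--\'Alvarez-Gavela--Courte--Kragh \cite{AACK}]\label{theo:AACK}
Let $Q$ be a closed connected manifold and $\Lambda\subset T^*Q$ a closed connected exact Lagrangian. The projection $\Lambda\to Q$ is a homotopy equivalence whose normal invariant in $[Q,G/O]$ is 2--torsion.
\end{theo}

\section{3--point blow-ups of \texorpdfstring{$\CP^2$}{CP2}}\label{sec:blowup}

We first compute the Seidel elements of enough loops, and then find all the relations between them by expanding at $t=1$.

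\subsection{Seidel elements}

We work in the degree 4 part of quantum homology and omit $q$. For $\{i,j,k\}=\{1,2,3\}$, set
\[
x_i=E_i,\qquad y_i=H-E_j-E_k,\qquad \alpha=H-E_1-E_2-E_3,\qquad b=\omega(\alpha)\geq0\,.
\]
The facets of the moment hexagon have classes $x_i$ and $y_i$. The presentation of the quantum homology of a Fano toric manifold \cite[Section 5.1]{MT} reads
\begin{equation}\label{eq:batyrev}
y_i=x_i+\alpha,\quad x_iy_i=t^{\delta_i-\nu},\quad x_jx_k=t^{-\delta_i-b}y_i,\quad y_jy_k=t^{-\delta_i}x_i\,.
\end{equation}
After eliminating the $y_i$'s, these relations are equivalent to
\begin{equation}\label{eq:relations}
x_i(x_i+\alpha)=t^{\delta_i-\nu}\quad(i=1,2,3),\qquad x_1x_2x_3=t^{-\nu-b}\,.
\end{equation}
By Part \textbf{A}, $\Sei(\Gamma_i)=x_it^{\kappa_i}$. If $\delta_i=\delta_j$, a lattice reflection of the hexagon exchanges the facets of $E_i$ and $E_j$, so that $\kappa_i=\kappa_j$.

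The classes with $c_1=0$ and square $-2$ are $\pm\alpha$ and the $E_i-E_j$. Let $\mathcal R$ be the set of those which have positive area. Then $N_\omega\leq\#\mathcal R$.

\begin{lemm}\label{lemm:roots}
For each $\beta\in\mathcal R$, there is a Hamiltonian circle action $\Gamma_\beta$ on $(\X_3,\omega)$ with $\Sei(\Gamma_\beta)=\beta\,t^{\kappa_\beta}/(1-t^{-\omega(\beta)})$ for some $\kappa_\beta\in\R$.
\end{lemm}

\begin{proof}
Suppose that $\delta_i>\delta_j$. Cutting corners in other ways, we get a toric structure on $(\X_3,\omega)$ whose facets are, in cyclic order,
\[
E_i-E_j,\quad E_j,\quad H-E_i-E_j,\quad H-E_k,\quad E_k,\quad H-E_i-E_k\,.
\]
If moreover $b>0$, we get another one with facets
\[
\alpha,\quad E_j,\quad E_i-E_j,\quad H-E_i,\quad H-E_k,\quad E_k\,.
\]
In both cases \eqref{eq:nef} applies to the first facet.

There remains the case $\beta=\alpha$ with $\delta_1=\delta_2=\delta_3$. Take the semifree circle action on $\CP^2$ whose maximum is a line, and blow up equivariantly at three points of this line. Now change one of the sizes slightly, through invariant symplectic forms. By Karshon's classification \cite{Karshon}, the action becomes the one attached to the facet $\alpha$ above. The coefficients of a Seidel element are Gromov--Witten invariants of the associated fibration over $S^2$, and these do not change along the deformation. So \eqref{eq:nef} also holds for equal sizes.
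\end{proof}

\subsection{The kernel}

Let $\mathcal K\subset\mathcal T$ be zero if $b>0$. If $b=0$, let it be generated by the classes $2(\Gamma_i-\Gamma_j)$ with $\delta_i=\delta_j$.

\begin{prop}\label{prop:relations}
The class $g=\sum m_i\Gamma_i+\sum_{\beta\in\mathcal R}n_\beta\Gamma_\beta$ lies in $\ker\Sei$ if and only if all the $n_\beta$'s vanish and $\sum m_i\Gamma_i\in\mathcal K$.
\end{prop}

\begin{proof}
When $b=0$, the difference of the last two relations in \eqref{eq:batyrev} gives
\begin{equation}\label{eq:z}
\alpha\,(x_i-t^{-\delta_i}-z)=0,\qquad\text{where } z=x_1+x_2+x_3+\alpha\,.
\end{equation}
If also $\delta_i=\delta_j$, then $\alpha(x_i-x_j)=0$, hence $x_i^2=x_j^2$ by \eqref{eq:relations}. Since $\kappa_i=\kappa_j$, this proves $\mathcal K\subset\ker\Sei$.

Conversely, assume that $\Sei(g)=1$. Let $\F\subset\Piuniv$ be the subfield generated by the real powers of $t$. All our Seidel elements belong to the $\F$--algebra $\mathcal A$ presented by \eqref{eq:relations}, which is a subalgebra of quantum homology. The substitution $t=e^{-h}$ embeds $\F$ in $\C((h))$. Put $\zeta=e^{2\pi\sqrt{-1}/3}$. At $h=0$, the equations \eqref{eq:relations} have the solutions
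\begin{align*}
P_0&:\quad x_1=x_2=x_3=1,\quad \alpha=0,\\
P_k&:\quad x_k=1,\quad x_i=x_j=-1,\quad\alpha=0\qquad(k=1,2,3),\\
P_4&:\quad x_1=x_2=x_3=\zeta,\quad\alpha=\zeta^2-\zeta\,.
\end{align*}
At each of them, the numbers $2x_i+\alpha$ and the sum of their inverses are non-zero, which says that the Jacobian is non-zero. So each extends to a solution in $\C[[h]]$, and defines a morphism $\mathcal A\to\C((h))$ sending $\Sei(g)$ to 1.

\emph{Orders of poles.} We have
\[
(x_i-x_j)(x_i+x_j+\alpha)=t^{\delta_i-\nu}-t^{\delta_j-\nu},\qquad \prod(x_i+\alpha)-\prod x_i=t^{-\nu}-t^{-\nu-b}\,.
\]
Thus, along each of our solutions, every $\beta\in\mathcal R$ divides a series with a simple zero at $h=0$. By Lemma \ref{lemm:roots}, $\Sei(\Gamma_\beta)$ has order $0$ if $\beta$ vanishes at $h=0$, and order $-1$ otherwise. The $\Sei(\Gamma_i)$'s have order 0.

Write $n_{ij}$ for the coefficient of whichever of $\pm(E_i-E_j)$ is in $\mathcal R$, and set absent coefficients to zero. The solution $P_4$ gives $n_\alpha=0$, and $P_k$ gives $n_{ik}+n_{jk}=0$ for $k=1,2,3$. Hence all the $n_\beta$'s vanish.

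\emph{Taylor coefficients.} We are left with $x_1^{m_1}x_2^{m_2}x_3^{m_3}=e^{\kappa h}$ along every solution, for one real number $\kappa$. Evaluating at $P_4$ shows that $3$ divides $\sum m_i$. Since $\sum\Gamma_i=0$, we may assume that $\sum m_i=0$. Evaluating at $P_k$ then shows that $m_k$ is even.

At $P_0,\dots,P_3$, write $\varepsilon_i=x_i(0)=\pm1$ and $u_i=x_i'(0)/x_i(0)$. Differentiating \eqref{eq:relations} gives $2u_i+\varepsilon_i\alpha'(0)=\nu-\delta_i$ and $\sum u_i=\nu+b$, whence $\alpha'(0)=-b/\sum\varepsilon_i$. The identity $\kappa=\sum m_iu_i$ becomes
\[
\kappa=-\tfrac12\sum m_i\delta_i\quad\text{at }P_0,\qquad \kappa=-\tfrac12\sum m_i\delta_i-b\,m_k\quad\text{at }P_k\,.
\]
If $b>0$, all the $m_k$'s vanish and we are done.

If $b=0$, we use the solution through $P_4$. There $\alpha\neq0$, so \eqref{eq:z} gives $x_i=e^{\delta_ih}+z(h)$ with $z(0)=\zeta-1$. The coefficient of $h$ in $\sum m_i\log x_i$ is $\zeta^{-1}\sum m_i\delta_i$. It must equal $\kappa$, so $\sum m_i\delta_i=0$. The coefficient of $h^2$ then reduces to $\frac{\zeta-1}{2\zeta^2}\sum m_i\delta_i^2$, so $\sum m_i\delta_i^2=0$. By Vandermonde's determinant, the $m_i$'s sum to zero over each set of indices on which $\delta_i$ takes a given value. As they are even, $\sum m_i\Gamma_i\in\mathcal K$.
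\end{proof}

\begin{proof}[Proof of Theorem \ref{theo:kernel}]
By Proposition \ref{prop:relations} and \eqref{eq:pi1}, the morphism $\mathcal T\oplus\Z^{\mathcal R}\to\pi_1(\Ham(\X_3,\omega))$ is injective. Its image has finite index because $N_\omega\leq\#\mathcal R$. So any $g\in\ker\Sei$ has a non-zero multiple in this image, and that multiple lies in $\mathcal K\subset\mathcal T$. The quotient by $\mathcal T$ is torsion-free, hence $g\in\mathcal T$. The proposition now gives $g\in\mathcal K$.
\end{proof}

\section{Hypersurfaces in abelian varieties}\label{sec:hypersurfaces}

\subsection{The manifolds}

Fix $n\geq5$. Let $C=\C/(\Z+i\Z)$ and $A=C^{n+1}$, with the flat form $\omega=\sum dx_j\wedge dy_j$. We use the covering
\[
\widehat A=\C^{n+1}/\Z^{n+1}=T^*\T,\qquad \T=\R^{n+1}/\Z^{n+1}\,.
\]
The zero section $\T$ is the fixed set of complex conjugation on $\widehat A$, and it embeds in $A$.

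Let $V$ be the space of meromorphic functions on $C$ which are holomorphic away from $\frac{1+i}2$ and have there a pole of order at most 5. Then $V^{\otimes(n+1)}$ is the space of sections of a very ample line bundle on $A$. We call a section $F$ \emph{real} if $F(\bar z)=\overline{F(z)}$. If a real section has a smooth zero divisor $M$, then $K=M\cap\T$ is a union of components of the fixed set of an anti-symplectic involution. It is thus a closed Lagrangian of $M$, possibly disconnected.

\begin{lemm}\label{lemm:M}
There is a real section $F$ whose zero divisor $M$ is smooth and contains a Lagrangian sphere $L$ which meets $K$ transversally in exactly one point.
\end{lemm}

\begin{proof}
Write points of $\C^{n+1}$ as $(z,w)\in\C^n\times\C$, and consider $P=\sum z_j^2+w^3+w$. The smooth hypersurface $\{P=0\}$ contains the sphere
\[
L_0=\big\{(e^{-i\pi/4}x,\,iv)\;\big|\;x\in\R^n,\ 0\leq v\leq1,\ |x|^2=v-v^3\big\}\,.
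\]
This sphere lies in a Lagrangian subspace of $\C^{n+1}$, so it is Lagrangian in $\{P=0\}$. It meets the real locus only at the origin. There the two tangent spaces are $e^{-i\pi/4}\R^n$ and $\R^n$, which are transverse in $\C^n$.

By Riemann--Roch, elements of $V$ have arbitrary 3--jets at $0$. Hence there are real sections $G_1,G_2,G_3$ which agree with $w$, $\sum z_j^2$, $w^3$ respectively, up to terms of order 4 at the origin. Set $F=\epsilon^2G_1+\epsilon G_2+G_3$. As $\epsilon\to0$, the function $\epsilon^{-3}F(\epsilon z,\epsilon w)$ converges to $P$ uniformly on compact sets. Real sections are Zariski dense, so by Bertini's theorem an arbitrarily small real perturbation of $F$ makes $M$ smooth.

Dilations preserve $\R^{n+1}$ and multiply $\omega$ by a constant. After dilation, $M$ and $K$ are $C^\infty$--close, on a large ball, to $\{P=0\}$ and to its real locus. Since $H^2(L_0;\R)=0$, Moser's argument moves $L_0$ to a nearby Lagrangian sphere $L$ of $M$. A single transverse intersection persists under such perturbations.
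\end{proof}

By the Lefschetz hyperplane theorem, $\pi_1(M)\cong\pi_1(A)$ and $\pi_2(M)=0$. Therefore the preimage $\widehat M\subset\widehat A$ of $M$ is connected, and we identify $K$ with $\widehat M\cap\T$. The theta function $\vartheta(z)=\sum_ke^{-\pi k^2+2\pi ikz}$ is real and 1--periodic, and its zeros are the simple zeros $\frac{1+i}2+\Z+i\Z$. Multiplying $F$ by $\vartheta^5$ in each variable gives a real holomorphic function $\widehat F\colon\widehat A\to\C$ which cuts out $\widehat M$ transversally.

For $r\geq1$, let $M_r$ be the quotient of $\widehat M$ by $i(r\Z\times\Z^n)$. It is an $r$--fold cyclic covering of $M$. Our examples are the projective varieties
\[
X=M_r\times C^m,\qquad m\geq0,
\]
with their product K\"ahler forms. They satisfy $\pi_2(X)=0$.

\subsection{The loops}

Choose a Weinstein neighbourhood $N\cong D^*_\epsilon S^n$ of $L$ in $M$ such that $K\cap N$ is the fibre over a point $o\in S^n$. Let $\phi$ be a loop as in Part \textbf{C}. The following construction is that of \cite[Section 3]{DRE}, and we include it for completeness.

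\begin{lemm}\label{lemm:loop}
There is a loop $\gamma$ in $\Ham(M,\omega)$, generated by a Hamiltonian with compact support in $N$, which preserves $K$. It acts on a ball in $K\cap N$ as $\phi$, and on the rest of $K$ as the identity.
\end{lemm}

\begin{proof}
Let $\tau$ be the model Dehn twist of $T^*S^n$. It moves a covector $\xi\neq0$ by the unit speed geodesic flow for time $\varrho(|\xi|)$. Here $\varrho=\pi$ near $0$, $\varrho=0$ near infinity, and $\varrho'<0$ wherever $0<\varrho<\pi$. Over $S^n\setminus\{\pm o\}$, the Lagrangian $\tau(T_o^*S^n)$ is the graph of the differential of a function of the distance to $o$.

Choose a ball $B$ with closure in $S^n\setminus\{\pm o\}$. Compose $\tau$ with a cut-off fibrewise translation by the opposite of this differential. We get a compactly supported symplectomorphism $\theta$ such that $\theta(T_o^*S^n)\cap T^*B$ is the zero section $B$.

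View $\phi_s$ as a diffeomorphism of $S^n$ supported in $B$, let $\Phi_s$ be its cotangent lift, and set
\[
\gamma_s=\theta^{-1}\,\Phi_s\,\theta\,\Phi_s^{-1}\,.
\]
This loop has compact support. The map $\Phi_s$ fixes $T^*_oS^n$ pointwise. It also preserves $\theta(T_o^*S^n)$, acting as $\phi_s$ on $B$ and trivially elsewhere. So $\gamma_s$ acts on $T_o^*S^n$ as required. Since $H^1_c(T^*S^n)=0$, the loop has a compactly supported Hamiltonian. Conjugating by a fibrewise dilation brings its support into $N$.
\end{proof}

The preimage of $K$ in $M_r$ consists of $r$ disjoint copies $K_j$ of $K$, $j\in\Z/r$, where $K_0$ is the image of $K\subset\widehat M$. The preimage of $N$ consists of $r$ disjoint copies $N_j$, numbered so that $N_j$ meets only $K_j$. Let $\gamma^j$ be the Hamiltonian loop on $X$ which is a copy of $\gamma\times\id$ on $N_j\times C^m$ and is the identity elsewhere.

\subsection{From a contraction to an exotic Lagrangian}

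\begin{prop}\label{prop:suspension}
Assume that $\sum_jk_j[\gamma^j]=0$ in $\pi_1(\Ham(X,\omega))$. Then for each $j$ and for one choice of sign in $\Sigma=\pm k_j\Sigma_\phi$, there is a Lagrangian $\Lambda\subset T^*(S^{n+2}\times T^m)$ diffeomorphic to $\Sigma\times T^m$.

Moreover, there is a ball $D\subset S^{n+2}$ such that $\Lambda$ coincides with the zero section over $D\times T^m$. The diffeomorphism identifies this part of $\Lambda$ with the product of a ball in $\Sigma$ and $T^m$, by the identity on $T^m$.
\end{prop}

\begin{proof}
Using deck transformations, we may take $j=0$. Consider the covering $Y=\widehat M\times T^*T^m$ of $X$ and its compact Lagrangian $Z=K\times T^m$. Let $\lambda$ be the restriction to $Y$ of $-\sum y_l\,dx_l$, summed over all $n+1+m$ coordinates. Then $d\lambda=\omega$, and $\lambda$ vanishes at every point of $Z$.

\emph{Step 1: lifting the contraction.} By assumption, there is a smooth family $\psi_{s,u}\in\Ham(X,\omega)$, $(s,u)\in\R^2$, with
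\[
\psi_{s,u}=\id\quad\text{if } s\notin(0,1)\text{ or }u\leq-1,\qquad \psi_{s,u}=\prod_j(\gamma^j_s)^{k_j}\quad\text{if }u\geq1\,.
\]
Let $\widehat\psi_{s,u}$ be its lift to $Y$ which is the identity for $u\leq-1$. It is also the identity for $s\notin(0,1)$. For $u\geq1$, it is the obvious lift of the loop. It then preserves $Z$, on which it acts as $\phi_s^{k_0}\times\id$.

Each path $u\mapsto\psi_{s,u}$ is a Hamiltonian isotopy, and so is its lift. Hence
\[
\widehat\psi_{s,u}^{\,*}\lambda-\lambda=df_{s,u}\,.
\]
Fix a point of $(K\setminus N)\times T^m$ and normalize $f_{s,u}$ to vanish there. As $Y$ is connected, this determines $f$, which is smooth in all the variables.

We claim that $f_{s,u}$ vanishes on $Z$ whenever $(s,u)$ is outside the rectangle $[0,1]\times[-1,1]$. Only the case $u\geq1$ needs an argument. In that case $f_{s,u}$ vanishes outside the preimage of $N\times C^m$, because the loop has a Hamiltonian supported in this preimage. It is locally constant on $Z$, because $Z$ is preserved and $\lambda|_Z=0$. Since $K\cap N$ is an open disc, every component of $K$ has points outside $N$. The claim follows.

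\emph{Step 2: a collar.} The function $\rho=|y|^2/2$ is proper on $\widehat M$. The union of the $\widehat\psi_{s,u}(Z)$ is compact, so it lies in $U\times T^*T^m$ for some sublevel set $U=\{\rho<R\}\subset\widehat M$.

The normal bundle of $\widehat M$ has a unique unit section $v$ with $d\widehat F(v)>0$, and $v(\bar x)=\overline{v(x)}$. The map $(x,\xi)\mapsto x+\xi v(x)$ from $\widehat M\times\C$ to $\widehat A$ commutes with conjugation and is symplectic along $\widehat M\times\{0\}$. Conjugation changes the sign of both symplectic forms, so Moser's argument with the radial primitive is equivariant. As $U$ is relatively compact, we obtain $\eta>0$ and an open symplectic embedding
\[
e\colon U\times Q\longrightarrow\widehat A,\qquad Q=\{u+ip\mid |u|<\eta,\ |p|<\eta\},
\]
which commutes with conjugation. Comparing fixed sets gives
\begin{equation}\label{eq:collar}
e^{-1}(\T)=K\times(-\eta,\eta)\,.
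\end{equation}
We now rescale the parameter $u$ so that the rectangle of Step 1 becomes $\Delta=[0,1]\times[-\eta/2,\eta/2]$. This does not affect the choice of $U$.

\emph{Step 3: suspending and shrinking.} Define $\iota\colon Z\times\R^2\to Y$ by $\iota(x,s,u)=\widehat\psi_{s,u}(x)$. On $Z\times\R^2$, the form $\iota^*\lambda-df$ vanishes in the directions of $Z$, so it can be written as $a\,ds+c\,du$. Give $Y\times T^*\R^2$ the primitive $\lambda-p'ds-p\,du$. The map
\[
J(x,s,u)=\big(\iota(x,s,u);\ s,\,p'=a;\ u,\,p=c\big)
\]
is an embedding, since $\iota$ is one for each fixed $(s,u)$. It pulls the primitive back to $df$, so it is Lagrangian. Outside $\Delta$, the map $\iota$ takes values in $Z$ and $f=0$, so that $a=c=0$. In particular $a$ and $c$ are bounded.

Since $\widehat M$ is a complex submanifold, its Liouville vector field is the gradient of $\rho$. The backward Liouville flow of $Y$ is therefore defined for all times. It maps $U\times T^*T^m$ into itself and fixes $Z$ pointwise. Compose $J$ with this flow for time $\ell$, and multiply $p$ and $p'$ by $e^{-\ell}$. This operation multiplies the symplectic form by a constant, so we still have a Lagrangian embedding, and it is unchanged outside $\Delta$. For $\ell$ large, we have $|p|<\eta$ on its image.

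Restricting to $|u|<\eta$, we get a Lagrangian copy $\Lambda_0$ of $Z\times\R\times(-\eta,\eta)$ in
\[
W=U\times Q\times T^*T^m\times T^*\R\,.
\]
Its part over $\Delta$ is compact. Its remaining part coincides, as a set, with that of the standard Lagrangian $K\times(-\eta,\eta)\times T^m\times\R$.

\emph{Step 4: inserting.} The map $e\times\id$ identifies $W$ with an open subset of $T^*(\T\times T^m\times\R)$. By \eqref{eq:collar}, the zero section meets $W$ exactly in the standard Lagrangian. Replace this piece of the zero section by $\Lambda_0$. We obtain an embedded Lagrangian which agrees with the zero section outside a compact set.

The torus $\T$ embeds as a hypersurface of $\R^{n+2}$. A tubular neighbourhood identifies $\T\times\R$ with an open subset of $S^{n+2}$ which misses a ball $D$. This gives an open symplectic embedding
\[
T^*(\T\times T^m\times\R)\subset T^*(S^{n+2}\times T^m)\,.
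\]
Extend our Lagrangian by the zero section, and call the result $\Lambda$.

It remains to identify $\Lambda$. The parametrization of $\Lambda_0$ is the standard one for $u<-\eta/2$ and for $s\notin(0,1)$. For $u>\eta/2$, it differs from the standard one by $\phi_s^{k_0}\times\id$. Thus $\Lambda$ is the product of $T^m$ with the manifold obtained by cutting $S^{n+2}$ along $B\times\R\subset K\times\R$ and regluing by $(x,s)\mapsto(\phi_s^{k_0}(x),s)$. By Part \textbf{C}, this manifold is $\pm k_0\Sigma_\phi$. Nothing was changed over $D\times T^m$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{theo:aspherical}]
We keep the notation of this section, so that $X$ has complex dimension $n+m$. Suppose that $\sum k_j[\gamma^j]=0$, and let $\Sigma$ and $\Lambda$ be given by Proposition \ref{prop:suspension} for some $j$.

If $m=0$, then $\Lambda$ meets each fibre over $D$ transversally in one point. Theorem \ref{theo:DRE} gives $k_j\Sigma_\phi\in bP_{n+3}$.

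If $m\geq1$, then $\pi_1(\Lambda)$ is carried by a torus $\{\mathrm{pt}\}\times T^m$ in the zero section, so $\Lambda$ is exact. For the same reason, the $T^m$--component of the projection $\pi\colon\Sigma\times T^m\to S^{n+2}\times T^m$ is homotopic to the second projection. After this homotopy, the preimage of $S^{n+2}\times\{\mathrm{pt}\}$ is $\Sigma$, mapped by a homotopy equivalence. The normal invariant of $\pi$ therefore restricts on this sphere to that of $\pm\Sigma$. Theorem \ref{theo:AACK} and Part \textbf{C} give $2k_j\Sigma_\phi\in bP_{n+3}$.

In complex dimensions 6 and 7, take $m=0$ and $n=6$ or $7$. By Part \textbf{C}, we can choose $\phi$ such that $\Sigma_\phi$ has order $p=2$ modulo $bP_{n+3}$. In complex dimension $8+m$, take $n=8$ and choose $\phi$ such that $\Sigma_\phi$ has order $p=3$ in $\Theta_{10}/bP_{11}$. In every case, the relation $\sum k_j[\gamma^j]=0$ forces $p$ to divide all the $k_j$'s. Hence
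\[
\sum k_j[\gamma^j]\longmapsto(k_j \bmod p)_{j\in\Z/r}
\]
is a well-defined morphism from the subgroup generated by the $[\gamma^j]$'s onto $(\Z/p)^r$.

Finally, $\Sei$ is trivial because $\pi_2(X)=0$. The group $\pi_1(\Ham(X,\omega))$ is abelian, so if it had fewer than $r$ generators, the same would be true of each of its subquotients.
\end{proof}

\begin{rema}
The smooth members of our linear system form a connected family, so they are all symplectomorphic by Moser's argument. The case $m=0$, $r=1$ thus shows that \emph{every} smooth member has a non-contractible Hamiltonian loop whenever $\Theta_{n+2}\neq bP_{n+3}$.
\end{rema}

\end{document}
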